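# Monotonicity is necessary for the nonlinear stability of a homogeneous collisionless plasma

Claude

*Autonomous unpublished manuscript*

**Abstract.** A homogeneous plasma whose distribution decreases with the particle energy is nonlinearly stable. We prove the converse for the Vlasov–Poisson system on $\mathbb T^3$. Every other decaying $C^1$ homogeneous equilibrium is nonlinearly unstable, even if it satisfies Penrose's condition and exhibits nonlinear Landau damping. Smooth perturbations that are arbitrarily small in a weighted supremum norm change the macroscopic velocity distribution by a fixed amount, while the electric field stays arbitrarily small.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, with its probability measure. Consider
$$\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=\nabla\Delta^{-1}(\rho-1),\qquad \rho=\int f\,dv \tag{1.1}$$
on $\mathbb T^3\times\mathbb R^3$. Every probability density $\mu(v)$ is an equilibrium. Call $\mu$ *monotone* if it is a nonincreasing function of $|v-v_0|$ for some $v_0$.

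**Previous results.** Monotone equilibria are stable by the argument of Newcomb and Gardner [9], made rigorous by Marchioro–Pulvirenti [18] and Batt–Rein [3].

Without monotonicity, the known instability theorems start from a growing mode. For (1.1), Penrose's criterion [21] detects such modes, and nonlinear instability then follows [12, 13, 1]. For inhomogeneous Vlasov–Maxwell equilibria, Lin–Strauss [14] found a sharp spectral criterion in the monotone case. Ben-Artzi [6] found sufficient conditions for a growing mode in the nonmonotone case.

Many nonmonotone equilibria have no growing mode. Anisotropic Maxwellians satisfy Penrose's stability condition, and so do radial shells such as $c(1+4|v|^2)e^{-|v|^2}$. Their small analytic or Gevrey perturbations are Landau damped [20, 5, 11].

In weaker topologies, there are unstable equilibria [8] and travelling waves [15] arbitrarily close to Penrose-stable ones. Echoes can also produce large or unbounded Sobolev norms [4, 17]. None of these results produces a departure of fixed size in a Lebesgue norm. The negative-energy perturbations of Morrison–Pfirsch [19] suggest that such a departure might occur. To my knowledge it had not been proved for any Penrose-stable equilibrium of (1.1).

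**New results.** Fix any $m>5$ and put
$$w(v)=\langle v\rangle^{-m},\qquad \|f\|=\sup_{x,v}|f|/w .$$
This norm controls the energy and every $L^p$ norm, $1\le p\le\infty$. An *admissible datum* is a nonnegative $f_0\in C_c^\infty(\mathbb T^3\times\mathbb R^3)$ of mass one. It generates a global classical solution [2]. Throughout, $\mu\in C^1(\mathbb R^3)$ is a probability density with $\mu=o(w)$ at infinity.

**Theorem 1.** *Suppose $\mu$ is not monotone. Then there is $a\in C_c^\infty(\mathbb R^3)$ such that, for every $\varepsilon>0$, there are an admissible datum $f_0$ and a time $T_*$ with*
$$\|f_0-\mu\|<\varepsilon,\qquad \sup_{0\le t\le T_*}\|E(t)\|_{L^\infty}<\varepsilon,\qquad \iint a(v)\,\big(f(T_*)-\mu\big)\,dx\,dv>1 .$$

**Theorem 2 (sharp nonlinear criterion).** *The following are equivalent, with limits taken over admissible data.*

1. *$\mu$ is monotone.*
2. *For every $1\le p<\infty$, $\ \sup_{t\ge0}\|f(t)-\mu\|_{L^p}\to0$ as $\|f_0-\mu\|\to0$.*
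3. *For every $a\in C_c^\infty(\mathbb R^3)$, $\ \sup_{t\ge0}\big|\iint a\,(f(t)-\mu)\big|\to0$ as $\|f_0-\mu\|\to0$.*

Thus Lyapunov stability in Lebesgue norms is governed by Gardner's condition and not by Penrose's. For example, a Maxwellian with any temperature anisotropy is unstable.

The perturbations we construct oscillate rapidly. We claim no Sobolev smallness and no bound on $T_*$. We do not treat lower dimensions, inhomogeneous equilibria or the Maxwell system.

**Idea of the proof.** Fix a lattice vector $e$ and put $q=e\cdot x$, $u=e\cdot v$. Regard $f$ as a family of functions on the cylinder $\{(q,u)\}$, one for each transverse velocity. We call these *slices*, and their integral the *marginal*. The unforced equation can imitate two operations.

* *Shifts* $q\mapsto q+s(v)$. A tiny self-generated pulse, followed by a long wait, produces an arbitrary shift (Section 3).
* *One fixed involution $A$* of the cylinder, applied to all slices, provided the marginal has a prescribed form (Section 4). It consists of a one-dimensional scattering solution followed by an almost perfect plasma echo [10]. The echo restores the wave that drove the scattering, so $A$ can be repeated without increasing the size of the perturbation.

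Words in these operations exchange particles between different velocities. Nonmonotonicity provides two groups of slices whose exchanges cancel in the marginal. A small reusable population then keeps the marginal fixed at every intermediate step (Section 5).

The stages are joined backwards in time, and each is much longer than all later ones. The fine structure left by one stage is therefore harmless to the next, by weak continuity of the flow.

## 2. Three tools

We write $\bar f$ for the $x$-average of $f$, and $f^{\ne}=f-\bar f$. The *modes* of $f$ are the indices of its nonzero Fourier coefficients in $x$. A function is *band-limited* if its Fourier transform in all variables is smooth and compactly supported. Weak convergence means convergence in distributions, always on sets bounded for $\|\cdot\|$.

Let $U_t\varphi(x,v)=\varphi(x-tv,v)$. The *profile* of $f(t)$ is $U_{-t}f(t)$. The density of $U_t\varphi$ has Fourier coefficients $\hat\varphi(k,kt)$.

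We often use the following consequence of shifting contours. Suppose a function is holomorphic in a strip and bounded there by a polynomial weight. Then smoothly removing its frequencies above $K$ changes it by $O(e^{-cK})$ in the same weighted supremum norm. For a fixed cutoff, $c$ depends only on the width of the strip.

We work with the weakly coupled system $(\mathrm{VP}_\kappa)$, whose field is
$$E[f]=\kappa\nabla\Delta^{-1}(\rho-\bar\rho),\qquad \kappa=N^{-2},\quad N\in\mathbb N .$$
If $f$ solves $(\mathrm{VP}_\kappa)$ and has mass one, then $f(Nt,Nx,v)$ solves (1.1), with field $NE(Nt,Nx)$.

Intermediate solutions may change sign. For data with $\|f_0\|<\infty$ the field is log-Lipschitz. The usual characteristic argument [16], applied to the positive and negative parts, gives a unique local solution. It continues as long as $\int\|E\|_\infty dt$ is bounded.

### 2.1. Stability on finite intervals

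**Lemma 2.1.** *(a) Let $f$ be a solution on $[t_0,t_1]$, and let $f_j(t_0)\rightharpoonup f(t_0)$ with bounded norms. Then for large $j$ the solution $f_j$ exists on $[t_0,t_1]$, $E[f_j]\to E[f]$ uniformly, and $f_j(t_1)\rightharpoonup f(t_1)$.*

*(b) Given $D,c>0$, the following holds for all small $\kappa$. For $\tau\to\infty$, let $f^a$ be transported by a field $E^a$ on an interval of length at most $5\tau$, from a datum of norm at most $D$. Suppose that $\int\|E^a\|_\infty dt\le1$, that $\|\nabla E^a(t)\|_\infty$ is bounded in $L^1_t\cap L^\infty_t$, and that*
$$\sup_t\|E[f^a]-E^a\|_{L^2}=O(e^{-c\tau}).$$
*Then for large $\tau$ the solution $f$ with the same datum exists on the whole interval. Moreover $E[f]-E^a\to0$ uniformly, and $f-f^a\rightharpoonup0$ at the final time.*

*Proof.* (a) As long as $\int\|E[f_j]-E[f]\|_\infty dt\le1$, the densities and currents are bounded. The fields are therefore equicontinuous in $(t,x)$. Every subsequential limit is a solution with datum $f(t_0)$, so it equals $f$. Hence the bound is never reached for large $j$, and the claims follow.

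(b) As long as $\int\|E[f]\|_\infty dt\le2$, the densities of $|f|$ and $|f^a|$ are at most $C(D)$. Let $d_X,d_V$ be the distances in $L^2(|f_0|\,dx\,dv)$ between the positions and between the velocities of the two flows.

Loeper's inequality [16] states that $\|\nabla\Delta^{-1}(\rho_1-\rho_2)\|_{L^2}\le\max_i\|\rho_i\|_\infty^{1/2}\,W_2(\rho_1,\rho_2)$ for nonnegative densities of equal mass. Applied to the positive and negative parts, it gives $\|E[f]-E[f^a]\|_{L^2}\le C\kappa\,d_X$. Thus $d=\sqrt\kappa\,d_X+d_V$ satisfies
$$d'\le\big(C(D)\sqrt\kappa+\kappa^{-1/2}\|\nabla E^a\|_\infty\big)\,d+O(e^{-c\tau}).$$
If $5C(D)\sqrt\kappa\le c/2$, then $d=O(e^{-c\tau/2})$. Interpolation with the uniform $C^{1/2}$ bound shows that $E[f]-E^a$ is exponentially small in $L^\infty$. This closes the bootstrap. ∎

### 2.2. Modes that carry no charge

Let $V$ be a line or plane spanned by lattice vectors. A *$V$-field* takes values in $V$ and is invariant under translations along $V^\perp$.

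**Lemma 2.2.** *Let $f$ be transported by a $V$-field, and let $H$ be its profile at some time. Let $H^{(k)}$ be the part of $H$ with modes in $k+V$. Then for all $t$,*
$$|\hat\rho(t,k)|\le\int_{\mathbb T^3}\int_V\Big|\int_{V^\perp}H^{(k)}(x,v'+v'')\,e^{-itk\cdot v''}dv''\Big|\,dv'\,dx. \tag{2.1}$$
*In particular, suppose the modes of $H$ are at distance at least $d>0$ from $V$, and its $v''$-frequencies are at most $K$. Then $\rho(t)=0$ for $|t|>K/d$.*

*Proof.* The particle with profile coordinates $(x,v)$ is at $x+tv+X(t,x,v)$ at time $t$. The function $X$ is invariant under translations of $x$ and $v$ along $V^\perp$. In the formula $\hat\rho(t,k)=\iint He^{-ik\cdot(x+tv+X)}$, the first invariance removes the modes outside $k+V$. The second allows us to integrate in $v''$ first. ∎

Let $V=\mathbb Rp$ with $p$ primitive, and fix $c>0$. The image of $f$ under $(q,u)=(p\cdot x,\,p\cdot v/c)$, called its $p$-marginal, is transported by a one-dimensional flow. It determines the modes of $\rho$ in $V$. If the other modes of $\rho$ vanish, then $(\mathrm{VP}_\kappa)$ reduces, in the time variable $ct$, to
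$$\partial_tB+u\partial_qB+\mathcal E\partial_uB=0,\qquad \partial_q\mathcal E=\gamma(\rho-\bar\rho),\quad\bar{\mathcal E}=0,\qquad\gamma=\kappa/c^2. \tag{2.2}$$

### 2.3. One-dimensional pulses

Put $|F|_\lambda=\sup_\eta e^{\lambda|\eta|}|\hat F(\eta)|$. A *generator* is a real band-limited $g(q,u)$ with zero $q$-mean. It is *causal* if $\hat g(n,nt)=0$ for all $n$ and all $t\le0$. Subscripts $n$ denote Fourier coefficients in $q$.

**Lemma 2.3.** *For $0<\lambda\le1$ there is $c_\lambda>0$ with the following property. Let $F(u)$ be real and integrable, with $\gamma|F|_\lambda\le c_\lambda$, and let $g$ be a generator. For small $\sigma$, the solution of (2.2) with $B(0)=F+\sigma\gamma^{-1}g$ is global, and*
$$|\mathcal E_n(t)|\le C\sigma e^{-\lambda|n|(1+|t|)/2}. \tag{2.3}$$
*If $g$ is causal, then $\mathcal E=0$ for $t\le0$.*

*In profile coordinates, the flow maps are holomorphic and equal to $\mathrm{id}+O(\sigma)$ for $|\operatorname{Im}q|,|\operatorname{Im}u|<\lambda/4$. They converge at the rate $e^{-\lambda|t|/6}$ as $t\to\pm\infty$. On the same strip, the map from $-\infty$ to $+\infty$ is*
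$$\mathrm{id}+\sigma(\theta^*,\theta)+O(\sigma^2),\qquad\partial_q\theta^*=-\partial_u\theta, \tag{2.4}$$
*where $\theta$ and $\theta^*$ have zero $q$-mean. All constants depend only on $g$ and $\lambda$.*

*The kick $\theta=\theta[g,\gamma F]$ depends continuously on $\gamma F$ in the norm $|\cdot|_\lambda$. For fixed $\gamma F$, including $\gamma F=0$, every smooth function with zero $q$-mean is a $C^1_{\rm loc}$ limit of kicks of causal generators. If the function is odd in $q$, it is also a limit of kicks of generators even in $q$.*

*Proof.* We use a variant of the norms in [5, 11]. By time reversal, consider $t\ge0$. Let $H$ be $\gamma$ times the profile. It solves $H=\gamma F+\sigma g-\mathcal Q(H,H)$, where
$$\widehat{\mathcal Q}(H,H')(t,n,\eta)=\int_0^t\sum_{l\ne0}\frac{\eta-ns}{l}\,\hat H(s,l,ls)\,\hat H'(s,n-l,\eta-ls)\,ds .$$
Set $\langle n,\eta\rangle=1+|n|+|\eta|$, $\ \lambda(t)=\frac\lambda2+\frac{\lambda}{4\sqrt{1+t}}$, and $W_t=\langle n,\eta\rangle^4e^{\lambda(t)\langle n,\eta\rangle}$. Define
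$$\mathcal N(H)=\sup W_t|\hat H|,\qquad\mathcal R(H)=\sup_{t,\;n\ne0}(1+t)^3\,W_t(n,nt)\,|\hat H(t,n,nt)| .$$
We claim that
$$(\mathcal N+\mathcal R)\big(\mathcal Q(H,H')\big)\le C\,\mathcal R(H)\,\mathcal N(H'). \tag{2.5}$$
Indeed, $W_t|\widehat{\mathcal Q}|$ is at most $C\mathcal R(H)\mathcal N(H')$ times
$$\int_0^t\sum_{l\neq0}\frac{|\eta-ns|\,e^{-(\lambda(s)-\lambda(t))\langle n,\eta\rangle}}{(1+s)^3}\Big(\langle l,ls\rangle^{-4}+\langle n-l,\eta-ls\rangle^{-4}\Big)\,ds .$$
This integral is bounded. For its first part, use $|\eta-ns|\le(1+s)\langle n,\eta\rangle$ and $(1+s)^{-2}\le C|\lambda'(s)|$. For its second part, use $|\eta-ns|\le(1+s)\langle n-l,\eta-ls\rangle$.

Now let $\eta=nt$ with $n\ne0$ and $t\ge1$, and put $z=|n|(t-s)$. The numerator is at most $ze^{-cz/\sqrt t}\le C\sqrt t$, and it is $O(t^{-3})$ when $z\ge t/4$. When $z<t/4$ we have $s\ge3t/4$, and $|nt-ls|\ge t/2$ for $l\ne n$. Apart from the term $\langle0,z\rangle^{-4}$, the brackets then sum to $O(t^{-2})$. Since $\int z\langle0,z\rangle^{-4}ds\le C$, the whole integral is $O(t^{-3})$. This proves (2.5).

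The contraction principle gives $H$. By (2.5), $\mathcal R(H)+\mathcal N(H-\gamma F)\le C\sigma$, which proves (2.3). It also follows that $\hat H(t,n,nt)=\sigma\rho^1_n(t)+O(\sigma^2)$ in the seminorm $\mathcal R$, where
$$\rho^1_n(t)+\gamma\int_0^t(t-s)\hat F(n(t-s))\,\rho^1_n(s)\,ds=\hat g(n,nt). \tag{2.6}$$
By (2.5) again, $\rho^1$ depends continuously on $g$ and $\gamma F$.

The profile characteristics are $(\dot q,\dot u)=(-t,1)\,\mathcal E(t,q+tu)$. By (2.3), the field in this equation is $O(\sigma e^{-\lambda|t|/6})$ for $|\operatorname{Im}q|,|\operatorname{Im}u|<\lambda/3$. The statements about the flow follow, with
$$\theta_n(u)=\frac1{in}\int\rho^1_n(t)e^{intu}dt .$$

Finally, prescribe finitely many $\rho^1_n\in C_c^\infty(\mathbb R)$. Equation (2.6) defines a function $g$ that is a limit of generators in $\mathcal N+\mathcal R$. The resulting $\theta_n$ are dense in $C^1_{\rm loc}$ even if $\rho^1_n$ is supported in $t>0$, because the Fourier transform of a compactly supported distribution is entire. That support condition makes $g$ causal. If instead $\theta$ is odd, then $\rho^1(-t,-q)=\rho^1(t,q)$, which makes $g$ even. ∎

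## 3. Seeds and shifts

In this section and the next we fix a test function $a$, a primitive $e\in\mathbb Z^3$, and a number $\varepsilon_0>0$. We also fix a positive $C^1$ probability density $\mu_1(v)$ equal to $c_*w$ for large $|v|$. All of these are chosen in Section 5.

Write $q=e\cdot x$ and $u=e\cdot v$. Let $y$ be the projection of $v$ on $e^\perp$, with measure normalized so that $dv=du\,dy$. A function of $(q,v)$ is called *planar*. Maps of the cylinder act on planar functions slice by slice.

Let $Mf(q,u)$ be the $e$-marginal of $f$, and put $\|h\|_j=\sup\langle u\rangle^j|h|$. The function
$$\omega_0=w^2\Big/\int w^2dy\ \le\ C\langle u\rangle^{2m-2}w^2$$
lifts marginals. That is, $M(h\omega_0)=h$ and $\|h\omega_0\|\le C\|h\|_{m-2}$. Moreover $h\omega_0=o(w)$ if $h=o(\langle u\rangle^{2-m})$.

"The strip" is the set $|\operatorname{Im}q|,|\operatorname{Im}v|<\lambda_0$. Here $\lambda_0=\lambda_0(m,e)$ is small; in particular $w$ is holomorphic there, with small argument.

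### 3.1. The burst

Let $F_0$ be the convolution of $M\mu_1$ with a band-limited probability density. Take $\kappa$ small, an even generator $g_0$, and then $b>0$ small.

The *burst* is the solution of (2.2) with $\gamma=\kappa$ and $B(0)=F_0+b\kappa^{-1}g_0$, given by Lemma 2.3 with $\lambda=1$. Let $B_\pm$ be its profiles at $\pm\infty$. Let $\Phi$ be its scattering map, so that $B_+\circ\Phi=B_-$.

The burst is invariant under $(t,q)\mapsto(-t,-q)$. With $R(q,u)=(-q,u)$, this gives $B_+\circ R=B_-$ and $R\Phi R=\Phi^{-1}$. Therefore
$$A:=R\circ\Phi\quad\text{satisfies}\quad A^2=\mathrm{id},\qquad B_-\circ A=B_- . \tag{3.1}$$
The profiles $B_\pm$ have the same mean, which we call $F$. Moreover,
$$B_\pm-F_0=O(b\langle u\rangle^{1-m})\ \text{ in the strip},\qquad B_\pm-F_0=o(\langle u\rangle^{1-m})\ \text{ for real }|u|\to\infty . \tag{3.2}$$
The first bound holds because $F_0'=O(\langle u\rangle^{1-m})$ in strips. The second holds because the velocity change $\int_0^{\pm\infty}\mathcal E(t,q(t)+tu(t))\,dt$ tends to zero as $|u|\to\infty$, by the Riemann–Lebesgue lemma.

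### 3.2. Seeds

A solution of $(\mathrm{VP}_\kappa)$ is *successful* if it exists up to some time $t_*$, satisfies $\sup_{t\le t_*}\|E\|_\infty<\varepsilon_0$, and has $\iint a\,(f(t_*)-\mu)>1$.

Let $\mathcal X$ be the set of continuous $\varphi$ with $\varphi/w\to c_*$ as $|v|\to\infty$, uniformly in $x$. A *seed* is a $\varphi\in\mathcal X$ such that:

* $\overline{M\varphi}=F$;
* $U_t\varphi$ has constant density for all sufficiently negative $t$;
* the solution equal to $U_t\varphi$ at those times is successful.

Let $\mathfrak d(f)$ be the distance in $\|\cdot\|$ from $f$ to the set of seeds. Our goal is to find a seed near $\mu$. Lemma 2.1(a) gives the following openness property.

> **(O)** Let $\varphi$ be a seed, $T$ sufficiently large, and $D'<\infty$. There is a weak neighbourhood $\mathcal O$ of $\varphi$ such that every datum $U_{-T}\varphi'$ with $\varphi'\in\mathcal O$ and $\|\varphi'\|\le D'$ generates a successful solution.

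A seed is *regular* if $\varphi^{\ne}$ is band-limited and $\bar\varphi$ is holomorphic and $O(w)$ in the strip.

**Lemma 3.1.** *Every seed is a norm limit of regular seeds.*

*Proof.* Convolve $\varphi$ in $(x,v)$ with a band-limited approximate identity, obtaining $\varphi'$. Then add $(F-\overline{M\varphi'})\omega_0$. These operations preserve the conditions $\hat\varphi(k,kt)=0$ for $k\neq0$, and the results converge to $\varphi$ in norm. By (O) they are eventually seeds.

Fix one of them, whose nonzero modes have frequencies at most $K$. Multiply these modes by $h(v/j)$, where $h$ is band-limited and $h(0)=1$. For large $j$, the result has constant density under the free flow for $t\le-K-2$. It converges in norm as $j\to\infty$, so (O) applies again. ∎

### 3.3. Shifts

Call a unit vector $\nu_0$ *generic* if $\operatorname{span}(e,\nu_0)$ is a plane whose only lattice vectors are the multiples of $e$. Generic vectors are dense.

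**Lemma 3.2.** *(a) Let $\varphi$ be a regular seed, $\nu_0$ generic, and $s\in C^\infty(\mathbb R)$. Then $\varphi(x+s(\nu_0\cdot v)\nu_0,v)$ is a norm limit of seeds. If $e\cdot\nu_0\ne0$ and $s(r)=Lr$ with $L$ large, these seeds can be chosen regular and with marginal exactly $F$.*

*(b) If $f\in\mathcal X$ is planar and $s\in C(\mathbb R^3)$, then $\mathfrak d\big(f(q+s(v),v)\big)=\mathfrak d(f)$.*

*Proof.* (a) Take a primitive $p$ with $|p|$ large and $\nu=p/|p|$ close to $\nu_0$. Put $r=\nu\cdot v$ and $\varphi_1=\varphi(x+s(r)\nu,v)$.

The nonzero modes of $\varphi$ stay a fixed distance from $\mathbb Rp$. The shift does not change their velocity frequencies along $\nu^\perp$. By Lemma 2.2, $\varphi_1^{\ne}$ carries no charge for $t\le-T$ under any $\mathbb Rp$-field, with $T$ independent of $p$. Fix such a $T$, and a neighbourhood $\mathcal O$ from (O).

Let $\delta_1>0$. By Lemma 2.3 there is a causal $g$ such that $\theta[g,0](Q,r)$ is within $\delta_1$ of $s(r)$ for $|r|\le1/\delta_1$ and $Q$ outside an arc of length $\delta_1$. The arc accommodates the condition of zero mean.

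Put $\gamma=\kappa/|p|^2$. Let $h$ be band-limited on $\nu^\perp$ with integral one, and consider the incoming profile
$$\varphi_1+\tau^{-1}\gamma^{-1}g\big(p\cdot(x-\tau v),r\big)\,h(v'') . \tag{3.3}$$
At time $-\tau$, its $p$-marginal is a datum for Lemma 2.3 with $\sigma=1/\tau$. The background is the $p$-marginal of $\bar\varphi$, whose norm $|\cdot|_{\lambda_0/2}$ is bounded uniformly in $\nu$. For large $|p|$ the lemma therefore applies, and the kick $\theta$ is close to $\theta[g,0]$.

Transport (3.3) by the resulting field. The other modes carry no charge, so this is an exact solution on $(-\infty,-T]$. Its field vanishes before time $-\tau$ and tends to zero as $\tau\to\infty$.

A velocity change $\theta\nu/\tau$ near time $-\tau$ changes the profile position by $\theta\nu$. So the profile flow up to time $-T$ is $(x,v)\mapsto(x+\theta\nu,v)+O(1/\tau)$. Choose $\delta_1$ small, then $p$, then $\tau$ large. The profile at time $-T$ is then close to $\varphi$ in $L^1$ and has bounded norm. It lies in $\mathcal O$, so (3.3) is a seed. These seeds converge in norm to the stated function.

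If $s(r)=Lr$, then (3.3) is regular. Its mode $ne$, $n\neq0$, has velocity frequencies within a fixed distance of $nL(e\cdot\nu)\nu$. For large $L$ these frequencies miss the line $\mathbb Re$. Hence the marginal is $F$.

(b) By (a) and Lemma 3.1, the isometries in (a) preserve the closure of the set of seeds. They therefore preserve $\mathfrak d$. On planar functions, their compositions shift $q$ by any finite sum $\sum_j s_j(\nu_j\cdot v)$, with $\nu_j$ generic and $e\cdot\nu_j\ne0$. Such sums approximate $s$ locally uniformly, as trigonometric polynomials do. This suffices because $f^{\ne}=o(w)$. ∎

## 4. A burst followed by an echo

The next proposition says that a state can undergo $A$ if its marginal is close to $B_-$. It is stated in terms of the state $f$ just after the burst.

**Proposition 4.1.** *Given $D$, let $\kappa$ be small in terms of $D,m,e,F_0$. Given $g_0$ and $\varepsilon_0$, let $b$ be small. Suppose $f\in\mathcal X$ is planar, $\|f\|\le D$, $r_0\ge1$, and*
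$$\sup_{|v|\ge r_0}\frac{|f^{\ne}|}{w}+r_0^m\Big(\mathfrak d(f\circ R)+\|Mf-B_+\|_{m-2}\Big)<\delta<1 .$$
*Then $\mathfrak d(f\circ\Phi)\le C\delta$, where $C=C(m,e)$.*

*Proof.* We use three events: the burst at time $0$, an oblique pulse at time $\tau$, and a focusing pulse at time $2\tau$. The echo occurs at time $4\tau$. The oblique pulse lets us prescribe the $e$-marginal independently before and after it, which decouples the other two events.

**Step 1. The target.** Fix a generic $\nu_0$ at an angle between $40^\circ$ and $50^\circ$ to $e$, and put $r^0=\nu_0\cdot v$. By Lemmas 3.1 and 3.2(a), there are $L\ge1$ and a regular seed $\psi$ with
$$M\psi=F,\qquad\|\psi-f(-q-Lr^0,v)\|<\delta r_0^{-m}.$$
Write $\psi=\psi_1+G$, where $\psi_1$ contains the modes in $\mathbb Ze$. Then $\psi_1$ satisfies the same two conditions, and $\|G\|\le2\delta$.

The finitely many modes of $G$ stay a fixed distance from every plane $P$ close to $\operatorname{span}(e,\nu_0)$. Fix $T$ so large that $G$ carries no charge for $t\le-T$ under any such $P$-field. Fix a neighbourhood $\mathcal O$ of $\psi$ as in (O), with $D'=C(D+1)$ and $C$ large.

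**Step 2. A state with the exact marginal.** Let $0\le\chi_0\le1$ be smooth, zero for $r\le r_0$ and one for $r\ge r_0+1$. For large $\Lambda$ put
$$s(r)=Lr+\Lambda r\chi_0(r).$$
Let $\tilde s$ and $\tilde\chi$ be the convolutions of $s$ and $\chi_0(\cdot-1)$ with a narrow band-limited probability density. Define
$$\omega=\frac{w^2\tilde\chi(r^0)}{\int w^2\tilde\chi(r^0)\,dy},\qquad\ell^0=B_+-M\big[\psi_1(-q-\tilde s(r^0),v)\big],$$
$$f_1=\psi_1(-q-\tilde s(r^0),v)+\ell^0\omega .$$
Then $Mf_1=B_+$, and $\ell^0$ has zero $q$-mean.

For a narrow enough kernel, the first term of $f_1$ differs from $f$ by at most $C\delta(r_0^{-m}+\mathbf 1_{r^0\ge r_0})w$. Hence $|\ell^0|\le C\delta(r_0+|u|)^{2-m}$. The denominator of $\omega$ is at least $c(r_0+|u|)^{2-2m}$, so $\omega\le C(r_0+|u|)^{m-2}w$. Therefore
$$\|f_1-f\|\le C\delta . \tag{4.1}$$

The function $f_1$ is holomorphic and $O(w)$ in the strip. To bound the denominator of $\omega$ from below there, integrate over a contour on which $r^0$ is real. By (3.2),
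$$f_1^{\ne}=O(\langle u\rangle^{m-1}w^2)\ \text{ in the strip},\qquad f_1^{\ne}=o(\langle u\rangle^{m-1})\,w^2\ \text{ for real }|u|\to\infty . \tag{4.2}$$

Put $f_2=f_1(q-s(r^0),v)$, and write $[h]=\sum_{n\ne0}\|h_n\|_{m-1}$. When first the kernel shrinks and then $\Lambda\to\infty$,
$$f_2\circ R\rightharpoonup\psi_1,\qquad[Mf_2]\to0 . \tag{4.3}$$
To see this, write $f_2\circ R=\psi_1(q+s-\tilde s,v)+\ell^0(-q-s,u)\,\omega$. In the first term, $\tilde s\to s$ uniformly, $\psi_1^{\ne}$ is band-limited, and $M\psi_1=F$.

In the second term, the limiting $\omega$ is supported where $s=(L+\Lambda)r^0$. So the Riemann–Lebesgue lemma applies to the integral in $y$, locally uniformly in $u$. By (3.2), the coefficients $\ell^0_n$ have majorants independent of $\Lambda$. These majorants are $o(\langle u\rangle^{1-m})$ and summable in $\|\cdot\|_{m-1}$. This proves (4.3).

From now on, *negligible* means tending to zero when limits are taken in the following order:

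1. $\tau\to\infty$;
2. $|p|\to\infty$ with $\nu=p/|p|\to\nu_0$, where $p$ is primitive;
3. $\delta_1\to0$, where $\delta_1$ is the accuracy of the two pulses;
4. the two limits in (4.3).

Constants in $O(\cdot)$ may depend on everything except $\tau$. Exponents and strip widths denoted by $c$ depend only on $m$ and $e$.

**Step 3. The two pulses.** Let $P=\operatorname{span}(e,p)$, $r=\nu\cdot v$, and $Q=p\cdot(x+\tau v)$. Let $z$ be the velocity coordinate normal to $P$, scaled so that $dv=du\,dr\,dz$. At fixed $v$, the pair $(q,Q)$ is uniformly distributed on $\mathbb T^2$. We regard profiles as functions of $(q,Q,u,r,z)$.

As in Lemma 3.2, use the term
$$\Gamma=\tau^{-1}\gamma^{-1}g(Q,r)h(v''),\qquad\gamma=\kappa/|p|^2,$$
with $g$ causal, to launch a pulse in direction $p$ at time $\tau$. Its background is the $p$-marginal of $\bar f_1$.

Let $\Psi$ be its profile flow over $[\tau/2,3\tau/2]$. This map fixes $z$ and acts on $(Q,r)$ by an area-preserving map $\mathrm{id}+O(1/\tau)$. It sends $(q,u)$ to $(q+\xi,u+\zeta)$, where
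$$\xi(Q,r)=\vartheta+O(1/\tau),\qquad\tau\zeta(Q,r)=-\vartheta+O(1/\tau),\qquad\vartheta=-(e\cdot\nu)\theta . \tag{4.4}$$
These bounds hold in a complex strip, uniformly for large $|p|$. Choose $g$ so that $\vartheta$ is $\delta_1$-close to $s(r)$ in $C^1$, for $|r|\le1/\delta_1$ and $Q$ outside an arc of length $\delta_1$.

Write $M\big((f_1+\Gamma)\circ\Psi^{-1}\big)=F_\tau+\ell$, where
$$F_\tau(u)=\int(\bar f_1+\Gamma)(Q,u-\zeta,r,z)\,dQ\,dr\,dz,\qquad\ell(q,u)=\int f_1^{\ne}(q-\xi,u-\zeta,r,z)\,dQ\,dr\,dz .$$
The displacements in these integrals are real. So $F_\tau$ and $\ell$ are holomorphic in a strip of width $c$. There $\ell=O(\langle u\rangle^{1-m})$ and $F_\tau-F=O(\tau^{-1}\langle u\rangle^{2-m})$.

Under the first three limits, each $\ell_n$ converges to $(Mf_2)_n$ locally uniformly. Large $u$ and large $n$ are controlled by (4.2). By (4.3), $[\ell]$ is negligible.

For small $\kappa$ and $b$, Lemma 2.3 applies to $F_\tau$ with $\gamma=\kappa$. The focusing pulse is the solution in direction $e$ with incoming marginal
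$$F_\tau+\Gamma_1,\qquad\Gamma_1=\tau^{-1}\kappa^{-1}g_1(q+2\tau u,u).$$
Choose $g_1$ causal, with kick $\theta_1(X,u)$ within $\delta_1$ of $-X$ for $|X|\le\pi-\delta_1$ and $|u|\le1/\delta_1$. Since $F_\tau\to F$, we can choose $g_1$ independently of $\tau$.

**Step 4. Matching the marginals.** We need a correction whose marginal is zero before $\Psi$ and almost exactly $\Gamma_1-\ell$ after it. Let $\mathfrak g$ be the standard Gaussian density. Let $\mathbb E$ denote integration against $\mathfrak g(r)\,dQ\,dr$, and set
$$\Pi(n,\eta)=\mathbb E\,e^{i(n\xi+\eta\zeta)} .$$
We claim that, with $c_L>0$ depending only on $L$,
$$|\Pi(n,\eta)|\le1-c_L\qquad\text{if } n\ne0\ \text{ and }\ \min(|\eta|,|\eta-2n\tau|)\le\tau/4 . \tag{4.5}$$

By (4.4), the function $\Xi=\xi+\eta\zeta/n$ equals $(1-\eta/(n\tau))\vartheta+O(1/\tau)$ in $C^1$. The prefactor has modulus in $[3/4,5/4]$. For $-1\le r\le0$ and $Q$ outside the exceptional arc, it follows that $L/2\le|\partial_r\Xi|\le2L$.

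Thus a fixed portion of the law of $\Xi$ modulo $2\pi$ has bounded density. Multiplication by $n$ preserves that density bound on $\mathbb T$. So a fixed portion of the law of $n\Xi$ stays away from any given point, and (4.5) follows.

Let $\chi$ be an even smooth cutoff, supported in $[-\frac14,\frac14]$ and equal to one on $[-\frac18,\frac18]$. Define $Z(q,u)$, of zero mean, by
$$\hat Z=\frac{\hat\Gamma_1-\chi(\eta/\tau)\,\hat\ell}{1-|\Pi|^2}.$$
For large $\tau$, the numerator is supported in the region (4.5).

We have $\partial_\eta^j\Pi=O(\tau^{-j})$ uniformly in $n$. Hence the multiplier acting on $\ell_n$ has kernel $\tau k_n(\tau u)$, where the $k_n$ are bounded in the Schwartz class and $|\int k_n|\le1/c_L$. It acts on $\ell_n$ as multiplication by $\int k_n$, with an error $O(\|\ell_n'\|_{m-1}/\tau)$. The same kernel bound, after a modulation, applies to $\Gamma_1$. Therefore
$$[Z]\le c_L^{-1}[\ell]+O(1/\tau),$$
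which is negligible.

These kernels also show that $Z=o(\langle u\rangle^{1-m})$ for real $u$. They show that $Z$ is holomorphic and $O(\langle u\rangle^{1-m})$ for $|\operatorname{Im}q|<c$, $|\operatorname{Im}u|<1/\tau$.

Set
$$J_0=\big\{Z(q+\xi,u+\zeta)-\mathbb EZ(q+\xi,u+\zeta)\big\}\ \mathfrak g(r)\ \langle u\rangle^{-1}\mathfrak g(z/\langle u\rangle).$$
Then $\|J_0\|\le C[Z]$ and $J_0=o(w)$. Integrating first in $z$ gives
$$MJ_0=0,\qquad\widehat{M(J_0\circ\Psi^{-1})}=(1-|\Pi|^2)\hat Z . \tag{4.6}$$

The functions $\xi$ and $\tau\zeta$ are real at real points and have bounded derivatives. So $J_0$ is holomorphic and $O(w)$ on
$$\Omega=\big\{|\operatorname{Im}q|,\ |\operatorname{Im}Q|,\ |\operatorname{Im}r|,\ \tau|\operatorname{Im}u|<c'\big\},$$
where $c'>0$ is independent of $p$ and $\tau$.

Finally, cut off the frequencies in $r$, at fixed $(q,Q,u,z)$, by setting $J=\chi\big(D_r/(|p|\tau)\big)J_0$. Then $MJ=0$, and $J$ has the same bounds as $J_0$. For large $|p|$ we have $\|J-J_0\|=O(e^{-\tau})$.

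**Step 5. An exponentially accurate solution.** Define $E^a$ to be

* the field of the burst on $[-\tau,\tau/2]$,
* the field of the oblique pulse on $[\tau/2,3\tau/2]$,
* the field of the focusing pulse on $[3\tau/2,4\tau-T]$,

and zero at earlier times. It is a $P$-field. For small $b$ and large $\tau$ it satisfies the size conditions of Lemma 2.1(b), and $|E^a|<\varepsilon_0/2$.

Let $f^a$ be the sum of two functions transported by $E^a$. The first has profile $H=f_1+\Gamma+J$ at time $\tau/2$. The second equals $U_{-T}G$ at time $4\tau-T$. By Step 1, the second never carries charge and has no modes in $P$. We claim that
$$\sup_{-\tau\le t\le4\tau-T}\|E[f^a]-E^a\|_{L^2}=O(e^{-c\tau}). \tag{4.7}$$
Only the modes $k=ne+jp$ need to be examined.

*First interval.* We have $MH=B_+$, which differs from the profile of the burst at time $\tau/2$ by $O(e^{-c\tau})$ in $L^1$. Transport preserves this bound, which handles $j=0$.

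For $j\ne0$, the inner integral in (2.1) evaluates the $r$-Fourier transform of the $j$-th $Q$-coefficient of $\Gamma+J$ at $j|p|(t-\tau)$. This vanishes for every $t\le\tau/2$, because the $r$-frequencies are at most $|p|\tau/4$.

*Second interval.* The $p$-marginal is exactly that of the oblique pulse, which handles $n=0$.

For $n\ne0$, the inner integral in (2.1) is the $u$-Fourier transform of $\int H_n\,dz$ at $nt$. The contribution of $f_1$ is $O(e^{-c|n|\tau})$ by holomorphy. The contribution of $J$ is zero, because $nt$ is at distance at least $\tau/2$ from both $0$ and $2n\tau$.

*Third interval.* By (4.6) and the holomorphy of $\ell$,
$$M(H\circ\Psi^{-1})=F_\tau+\Gamma_1+O(e^{-c\tau})\quad\text{in }L^1 .$$
This handles $j=0$.

Now keep $q,Q,u,z$ real. By (4.4), $\Psi^{-1}$ maps $\{|\operatorname{Im}r|\le c''\}$ into $\Omega$, for some $c''>0$ independent of $p$ and $\tau$. Shifting the $r$-contour in (2.1) gives the bound $O(e^{-c''|j||p|\tau/2})$ for $j\ne0$. For large $|p|$ this is $O(e^{-|j|\tau})$.

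The sum of $|k|^{-2}$ over the nonzero lattice points of any line is uniformly bounded. These estimates therefore give (4.7).

**Step 6. The seed.** Let $\varphi^a$ be the profile of $f^a$ at time $-\tau$. Then $\|M\varphi^a-B_-\|_{m-2}=O(e^{-c\tau})$. Put
$$\varphi=\varphi^a+\big(F+\chi(D_u/\tau)B_-^{\ne}-M\varphi^a\big)\,\omega_0 .$$
The change is exponentially small in norm. So (4.7) remains true when we transport $\varphi$ in place of $\varphi^a$.

We have $\varphi\in\mathcal X$ and $\overline{M\varphi}=F$. The density of $U_t\varphi$ is constant for $t\le-\tau$. For modes in $\mathbb Ze$ this follows from the cutoff, and for the other modes it was shown in Step 5. By (4.1) and $\|G\|\le2\delta$,
$$\|\varphi-f\circ\Phi\|\le C\delta+\text{negligible}.$$

It remains to prove success. Consider a particle with profile coordinates $(q,v)$ at time $\tau/2$. After the oblique pulse its coordinate is $q'=q+\vartheta+O(1/\tau)$. It meets the focusing pulse at $X=q'+2\tau u'$, where $u'$ is its current velocity. Its final position, extrapolated freely to time $4\tau$, is
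$$2X-q'+2\theta_1(X,u')+O(1/\tau).$$
Its velocity has changed by $O(1/\tau)$.

The flows preserve volume. So, outside a set of negligible $w$-measure, this position equals $-q-s(r^0)$ modulo $2\pi$, up to a negligible error. Also, any fixed mode outside $\mathbb Ze$ lies outside $P$ when $\nu$ is close to $\nu_0$, and then only $G$ contributes to it. Thus
$$U_Tf^a(4\tau-T)-(f_2\circ R+G)$$
is weakly negligible. By (4.3), $U_Tf^a(4\tau-T)$ converges weakly to $\psi$.

The exponent in (4.7) depends only on $m$ and $e$, and the data have norm at most $C(D+1)$. So Lemma 2.1(b) applies with $\kappa$ chosen in advance. The true solution starting from $U_{-\tau}\varphi$ has field less than $\varepsilon_0$ and reaches $U_{-T}\mathcal O$ with norm at most $D'$. By (O) it is successful. Hence $\varphi$ is a seed. ∎

## 5. Proof of Theorem 1

### 5.1. Where nonmonotonicity enters

**Lemma 5.1.** *If $\mu$ is not monotone, there are a primitive $e\in\mathbb Z^3$ and points $v,v'$ with $e\cdot v=e\cdot v'$ and $e\cdot\nabla\mu(v)>0>e\cdot\nabla\mu(v')$.*

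*Proof.* It suffices to find a real vector $e$, since we may then perturb $e$ and $v'$ and rescale $e$. Suppose there is none. Then for all $v\ne v'$, the projections of $\nabla\mu(v)$ and $\nabla\mu(v')$ on $(v-v')^\perp$ are linearly dependent.

Hence the lines $v+\mathbb R\nabla\mu(v)$, for $v$ in the nonempty open set $\{\nabla\mu\ne0\}$, are pairwise coplanar. They do not all lie in one plane, so they are all parallel or all concurrent.

If they are parallel, then $\mu$ is constant on parallel planes, which contradicts its decay. So they meet at a point $v_0$, and $\mu$ is radial about $v_0$. Since $\mu$ decays and is not monotone, its radial derivative is positive on one sphere and negative on another. A plane passing close to $v_0$, but not through it, meets both spheres. Its normal is a vector $e$ as required, a contradiction. ∎

Fix this $e$. Choose a compact interval $I_0$ and disjoint closed squares $Y_\pm\subset e^\perp$ with $\pm\partial_u\mu>0$ on $I_0\times Y_\pm$. Put
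$$Y=Y_+\cup Y_-,\qquad\varrho_+(u)=\int_{Y_+}\mu\,dy,\qquad\varrho(u)=\int_Y\mu\,dy .$$
The function $\varrho_+$ is strictly increasing on $I_0$. After shrinking one square, $\varrho$ takes equal values at the two ends of $I_0$.

There are then disjoint closed intervals $I'<I''$ in $I_0$, and $l_0>0$, with the following property. For every $\delta>0$ there are finitely many disjoint closed intervals $I_i\subset I'$, with disjoint translates $I_i+d_i\subset I''$, such that
$$\sum_i|I_i|\ge l_0,\qquad|\varrho(u+d_i)-\varrho(u)|\le\delta\quad\text{on }I_i . \tag{5.1}$$
This is clear if $\varrho$ is constant on $I_0$. Otherwise, by Sard's theorem, $\varrho$ maps two disjoint intervals $I',I''$ diffeomorphically onto the same interval. Subdivide that interval finely, and take subintervals of equal length in the corresponding preimages.

Choose $a_0\in C_c^\infty(\mathbb R^3)$ that vanishes for $y\in Y_-$. For $y\in Y_+$ let it depend only on $u$, and equal $-u$ on $I_0$.

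### 5.2. An exchange map

Let $\beta(q)$ be smooth and odd, with $\beta(\pi-q)=\beta(q)$ and $|\beta|\le1$. Let it equal $\operatorname{sgn}\sin q$ outside a set of measure $\delta$. Put $K_t(q,u)=(q,u+t\beta(q))$.

Let $S_i$ be the shift $q\mapsto q+s_i(u-d_i/2)$. Here $0\le s_i\le\pi$ is continuous, supported in $I_i$, and equal to $\pi$ on half of $I_i$. Define
$$\Theta_0=\prod_iK_{-d_i/2}\,S_i\,K_{d_i/2}.$$
This map preserves area. It is the identity outside the $|I_0|$-neighbourhood $I_0^+$ of $I_0$.

On each circle $\{u=\text{const}\}$, apart from a set of measure $O(\delta)$, its effect on $u$ is as follows. For $u\in I_i$, a fraction $s_i(u)/2\pi$ of the circle moves from $u$ to $u+d_i$. The same fraction moves from $u+d_i$ to $u$. All other points keep their value of $u$.

This follows directly for one factor. The other factors fix the points concerned, as long as the angles before and after the shift avoid the exceptional set. The same description holds for $\Theta_0^{-1}$.

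By (5.1) and the strict monotonicity of $\varrho_+$, there is $c_0>0$, independent of $\delta$, such that for small $\delta$
$$\sup_u\Big|\int\varrho\circ\Theta_0^{-1}\,dq-\varrho(u)\Big|\le C\delta,\qquad\iint(a_0\circ\Theta_0-a_0)\,\varrho_+\,dq\,du\ge c_0 . \tag{5.2}$$
Here $a_0$ is evaluated on $Y_+$. Set $a=12a_0/c_0$. This function depends only on $\mu$.

### 5.3. Choice of parameters

Let $\varepsilon$ be small. Take a cutoff $\chi_1(v)$ equal to one on a large ball containing $I_0^+\times Y$ and $\operatorname{supp}a$. Choose $u_0$ so that $\chi_1=0$ for $|u|\ge u_0-1$, and put $u_1=u_0+|I_0|+2$. Choose disjoint squares $Y',Y''\subset e^\perp$ outside the projection of $\operatorname{supp}\chi_1$. Put $Y^*=Y\cup Y'\cup Y''$.

Let $w_1>0$ be smooth, equal to one on $\{|u|\le u_1+3\}\times Y^*$, and equal to $w$ at infinity. Set
$$\mu_1=c_1\chi_1\mu+c_*w_1,$$
where $c_1$ normalizes the mass. By taking $\chi_1$ wide and then $c_*>0$ small, we arrange that $c_1\in[\frac12,2]$, $\|\mu_1-\mu\|<\varepsilon/4$ and $\|c_*w_1\|<\varepsilon/4$.

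Put $\varrho_1=\int_Y\mu_1\,dy$. It equals $c_1\varrho+\text{const}$ on $I_0^+$, and it is constant for $u_0-1\le|u|\le u_1+3$.

Define a lift $\omega_1$ like $\omega_0$, but with $w^2$ multiplied by a cutoff in $y$ that vanishes on $Y^*$ and equals one far away. Choose $F_0$ so that $|(F_0-M\mu_1)\omega_1|\le c_*w_1/4$.

Every state below is obtained from one within distance $1$ of $\mu$ by a rearrangement. The rearrangement fixes $y$, and it moves $u$ by at most $2$ except inside $\{|u|\le u_1+3\}\times Y^*$. All these states therefore obey a norm bound $D$ that is already determined. Fix $\kappa=N^{-2}$ as in Proposition 4.1, and put $\varepsilon_0=\varepsilon/N$.

Next take $\delta$ small, which fixes $\beta$ and $\Theta_0$. By Lemma 2.3, choose an even $g_0$ whose kick is within $\delta_2$ of $\beta$ in $C^1$ on $|u|\le u_1$. Let $S$ be a continuous shift supported in $|u|\le u_1$ and equal to $q\mapsto q+\pi$ on $|u|\le u_1-\frac12$. By (2.4), on $|u|\le u_1-1$,
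$$SA(q,u)=\big(\pi-q,\ u+b\beta(q)\big)+O(b\delta_2)+O_{g_0}(b^2).$$
The reflection $q\mapsto\pi-q$ commutes with $K_t$. By the discrete Gronwall inequality, $(SA)^{2j}$ approximates $K_{2jb}$, and $S(SA)^{2j}S$ approximates $K_{-2jb}$. The approximation is uniform for bounded $jb$ while the orbits stay in this region. The same holds for the inverses.

Taking $\delta_2$ and then $b$ small, we obtain a word $\Theta$ with the following properties.

* Its letters are an even number of copies of $A$, together with continuous shifts supported in $|u|\le u_1$.
* $\Theta^{\pm1}$ is as close as we wish to $\Theta_0^{\pm1}$, uniformly on $|u|\le u_0$.
* $\Theta$ is the identity on $|u|\ge u_1+1$, because $A^2=\mathrm{id}$.

Put $\varrho_2(u)=\int\varrho_1\circ\Theta^{-1}\,dq$. The map $\Theta^{-1}$ sends $\{u_0\le|u|\le u_1+1\}$ into the region where $\varrho_1$ is constant. Since $\Theta$ preserves area, (5.2) gives
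$$\sup|\varrho_2-\varrho_1|\le C\delta,\qquad\int_Y\iint(a\circ\Theta-a)\,\mu_1\,dq\,du\,dy\ge3 . \tag{5.3}$$

### 5.4. Keeping the marginal fixed

Let $n$ be a large integer. Let $h',h''$ be bumps of integral one supported in $Y',Y''$. Let $\chi_2(u)$ be compactly supported and equal to one on $|u|\le u_1+2$. Define
$$\mu_2=\mu_1-\tfrac1n\chi_2(u)\varrho_1(u)h'(y)+(\varrho_2-\varrho_1)(u)h''(y),\qquad f^0=\mu_2+(B_--M\mu_2)\,\omega_1 .$$
Then $f^0\in\mathcal X$ and $Mf^0=B_-$. If $\delta$, $1/n$ and $b$ are small, then $|f^0-\mu_1|\le c_*w_1/2$. Hence
$$f^0\ge c_*w_1/2,\qquad\|f^0-\mu\|<\varepsilon/2 . \tag{5.4}$$

**Lemma 5.2.** $\mathfrak d(f^0)=0$.

*Proof.* We first attach to each slice an auxiliary label $\alpha\in[0,1)^{n+1}$. All marginals now include integration in $\alpha$. The initial state $f^0$ does not depend on $\alpha$. The *content* of a set of labelled slices is the integral of the state over that set; it is a function of $(q,u)$.

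We perform $n$ rounds. In round $j$ the *active* slices are those in
$$\Big\{y\in Y,\ \tfrac{j-1}n\le\alpha_0<\tfrac jn\Big\}\ \cup\ \mathcal C_j,\qquad\text{where}\quad\mathcal C_j=\{y\in Y'\}\cup\Big\{y\in Y'',\ \alpha_0<\tfrac{j-1}n\Big\}.$$
Transport the state by the letters of $\Theta$ in turn. Apply each $A$ to all slices, and each shift to the active slices only. The active slices undergo $\Theta$. The others return to their previous state, since $A^2=\mathrm{id}$.

Finish the round by shifting the active slices by $2\pi\alpha_j\chi_3(u)$. Here $\chi_3$ is continuous, equals one on $|u|\le u_1+1$, and is supported in $|u|\le u_1+2$.

We claim that at the start of round $j$,
$$\text{the content of }\mathcal C_j\text{ is }\ \text{const}-\varrho_1/n\quad\text{on }|u|\le u_1+2 . \tag{5.5}$$
This holds for $j=1$. Before the last shift of round $j$ the state is independent of $\alpha_j$, so that shift averages the content in $q$. The round therefore changes the content of $\mathcal C_j$ to $\text{const}-\varrho_2/n$. The set $\mathcal C_{j+1}\setminus\mathcal C_j$ has content $\text{const}+(\varrho_2-\varrho_1)/n$. Adding the two proves (5.5) for $j+1$.

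By (5.5), the total active content is constant on $|u|\le u_1+2$ at the start of each round. During the round it alternates between this function and its composition with $A$. Both are constant wherever the shifts act. So no shift changes the active content. By (3.1), *the marginal equals $B_-$ after every operation.*

After all the rounds, each slice over $Y$ has undergone $\Theta$ once, followed by a shift. The other slices that meet $\operatorname{supp}a$ are unchanged. By (5.3) and (5.4), the final state satisfies $\iint a\,(f-\mu)>2$ if $\varepsilon$ is small.

We now remove the labels. Each shift is a continuous function of $u$ times a bounded function of $(y,\alpha)$ supported over $Y^*$. Replace the latter by a continuous function, periodic in $\alpha$ and supported over $Y^*$, that agrees with it outside a set of small measure. Then substitute $\alpha_j=\Lambda^{j+1}y_1 \bmod 1$, where $y_1$ is a coordinate of $y$.

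As $\Lambda\to\infty$, integrals in $y$ converge to integrals in $(y,\alpha)$, uniformly in $(q,u)$. This follows from the Riemann–Lebesgue lemma and trigonometric approximation in $\alpha$.

We thus obtain a sequence of chains $f^0,f^1,\dots,f^{i_*}$ of planar states in $\mathcal X$. The length $i_*$ and the first term $f^0$ are the same for all the chains. Each state comes from the previous one by a continuous shift or by composition with $A$. Along the sequence:

* $\|Mf^i-B_-\|_{m-2}\to0$ for each $i$;
* outside a fixed compact set, each $f^i$ equals $f^0$ or $f^0\circ A$;
* $\iint a\,(f^{i_*}-\mu)>2$.

Regularize $f^{i_*}$ and correct its mean marginal as in Lemma 3.1. The result has constant density under the free flow at very negative times, and it is already successful at those times. So $\mathfrak d(f^{i_*})\to0$.

Suppose that $\mathfrak d(f^{i+1})\to0$. If the step is a shift, Lemma 3.2(b) gives $\mathfrak d(f^i)\to0$. If $f^{i+1}=f^i\circ A$, apply Proposition 4.1 to $f=f^i\circ\Phi^{-1}$. This state satisfies $f\circ R=f^{i+1}$ and $Mf\to B_+$. For every large $r_0$ we get
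$$\limsup\mathfrak d(f^i)\le C\sup_{|v|\ge r_0}|f^{\ne}|/w .$$
The right side is the same for all the chains, and it tends to zero as $r_0\to\infty$. So $\mathfrak d(f^i)\to0$. Backward induction gives $\mathfrak d(f^0)=0$. ∎

### 5.5. Conclusion

By Lemma 5.2 and (5.4), there is a positive seed $\varphi$ with $\|\varphi-\mu\|<\varepsilon/2$. Its mass is $\int F=1$. For sufficiently negative $t_0$, the datum $U_{t_0}\varphi$ generates a successful solution. Since $\mu$ is homogeneous, $\|U_{t_0}\varphi-\mu\|<\varepsilon/2$.

Cut this datum off at large velocities, mollify it, and normalize its mass. Because $\mu=o(w)$, this gives admissible data within distance $\varepsilon$ of $\mu$ that converge weakly to $U_{t_0}\varphi$. By Lemma 2.1(a), one of them generates a successful solution.

Finally, translate time so that this solution starts at $t=0$, and pass to $f(Nt,Nx,v)$. This solves (1.1). The rescaling changes neither $\|f_0-\mu\|$ nor the integral against $a$. The field is less than $N\varepsilon_0=\varepsilon$. Theorem 1 is proved. ∎

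## 6. Proof of Theorem 2

Clearly (2) implies (3), and (3) implies (1) by Theorem 1. The implication from (1) to (2) is the classical rearrangement argument [9, 18, 3]; see also [7] for the related energy–Casimir method. We recall it for completeness.

By Galilean invariance take $v_0=0$. Let $f^*$ be the nonincreasing function of $|v|$ that is equimeasurable with $f(t)$. It does not depend on $t$. Rearrangement is a contraction in $L^1$, so $f^*\to\mu$ in $L^1$ as $\|f_0-\mu\|\to0$. Conservation of energy and Fatou's lemma give, uniformly in $t$,
$$\iint|v|^2f(t)\le\iint|v|^2f_0+\|E(0)\|_{L^2}^2=\int|v|^2\mu+o(1)\le\int|v|^2f^*+o(1).$$

Let $S\subset\mathbb T^3\times\mathbb R^3$, and let $S^*$ be the product of $\mathbb T^3$ and a centred ball, of the same measure as $S$. Then
$$\int_S|v|^2-\int_{S^*}|v|^2\ge c\,|S|^{-1/3}\,|S\triangle S^*|^2 .$$
Apply this to the superlevel sets of $f(t)$, and use the Cauchy–Schwarz and Hölder inequalities. We obtain
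$$\|f(t)-f^*\|_{L^1}^2\le C\|f_0\|_\infty^{2/3}\iint|v|^2\big(f(t)-f^*\big)=o(1),$$
uniformly in $t$. Interpolation with the conserved $L^\infty$ bound gives (2). ∎
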